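\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\charac}{\operatorname{char}}
\newcommand{\Sym}{\operatorname{Sym}}
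\newcommand{\yes}{$\exists$\textsf{PSC}}
\newcommand{\no}{$\nexists$\textsf{PSC}}

\begin{document}

\title{Toral Manifolds of Positive Scalar Curvature at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$ and every $\ell\ge 2p-2$, we represent the class of the $\ell$-torus in the integral homology of $(\Z/p)^\ell$ by a manifold of positive scalar curvature. This disproves a conjecture of Gromov and Hanke in every odd characteristic, and shows that the bound $\ell\le3$ in their torsion obstruction is optimal in characteristic $3$. As an application, we complete the proof of the Gromov--Lawson--Rosenberg conjecture for elementary abelian $3$-groups, and for elementary abelian $p$-groups in dimensions at least $2p-1$.
\end{abstract}

\maketitle

\section{Introduction}

The minimal hypersurface descent of Schoen and Yau \cite{SY} turns non-zero products of $1$-dimensional cohomology classes into obstructions to positive scalar curvature. Schick \cite{Sch} noticed that the method also sees torsion, and Gromov and Hanke \cite{GH} studied how many of the classes may have finite coefficients. As in their paper, we write \yes\ for manifolds that carry a metric of positive scalar curvature and \no\ for those that do not.

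Let $\F$ be a field. A homology class of degree $\ell$ is \emph{$\F$-toral} if some product of $\ell$ classes in $H^1(-;\F)$ is non-zero on it, and \emph{$\F$-atoral} otherwise. For closed oriented manifolds these terms refer to the fundamental class. A closed oriented Riemannian $n$-manifold is \emph{tor-$\ell/\F$-enlargeable} if, for each $\varepsilon>0$, it has a covering with a compactly supported $\varepsilon$-Lipschitz map to $S^{n-\ell}$ whose regular fibres represent an $\F$-toral class of the covering. The basic example is $Z\times\TT^{n-\ell}$, where $Z$ is an $\F$-toral $\ell$-manifold.

The main result of Gromov and Hanke \cite[Theorem 4.3]{GH} states that such manifolds are \no\ for $n\le7$, provided that $\charac\F=0$, or $\charac\F=2$ and $\ell\le2$, or $\charac\F$ is odd and $\ell\le3$. The bound in characteristic $2$ is sharp by work of Joachim \cite{Jo}. In odd characteristic they conjecture that no bound on $\ell$ is needed \cite[Conjecture 4.6]{GH}. The test case is the class
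\[
 \tau_\ell\in H_\ell\big((\Z/p)^\ell;\Z\big)
\]
of the map $\TT^\ell=\sB\Z^\ell\to\sB(\Z/p)^\ell$. It has order $p$, and its reduction mod $p$ is $\F_p$-toral. The existence theorems of Botvinnik--Rosenberg \cite{BR1,BR2} and Hanke \cite{Han16,Han21} have to exclude this class; for dimension $4$ see also \cite[Problem 9]{MT}. Recent preprints remove the dimension restriction from the enlargeability and Schoen--Yau--Schick obstructions \cite{BZ,Jia1,Jia2} and announce that \yes-manifolds are rationally inessential \cite{OAI}. These results do not decide the case of $\tau_\ell$ for $\ell\ge4$.

We show that the conjecture is false at every odd prime.

\begin{Theorem}\label{main}
Let $p$ be an odd prime.
\begin{enumerate}
\item[(a)] For $\ell\ge2p-2$, there is a closed connected oriented \yes-manifold of dimension $\ell$ with fundamental group $(\Z/p)^\ell$ whose classifying map represents $\tau_\ell$.
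\item[(b)] For $\ell\ge2p-1$, there is a closed connected $\F_p$-toral spin \yes-manifold of dimension $\ell$ with fundamental group $(\Z/p)^\ell$.
\end{enumerate}
\end{Theorem}

For $p=3$, part (a) covers all $\ell\ge4$, which is exactly the range left open in \cite{GH}. For $p\ge5$, we do not settle the cases $4\le\ell\le2p-3$; see Section \ref{sec:conj}.

Section \ref{sec:four} describes an explicit $\F_3$-toral \yes-$4$-manifold and is independent of the rest. The proof of Theorem \ref{main} occupies Sections \ref{sec:orb}--\ref{sec:main}. We construct an orbifold bordism from a union of tori to a union of orbifolds of positive scalar curvature, the essential ones being modelled on the Fermat hypersurface of degree $p$ in $\C P^p$. The bordism is singular only in codimension at least $4$, so its singularities can be removed by surgery.

In Theorem \ref{glr} we deduce the cases of the Gromov--Lawson--Rosenberg conjecture mentioned in the abstract. Example \ref{powers} gives \no-manifolds with non-spin universal covers whose Cartesian squares are \yes.

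Throughout, we use the equivariant form of the surgery theorem of \cite{GL,SY}, due to B\'erard Bergery \cite{BB}. The following local statement is \cite[Theorem 2]{Han08}.

\begin{Theorem}\label{surgery}
Let a finite group act isometrically on a manifold of positive scalar curvature, not necessarily compact. The result of an equivariant surgery of codimension at least $3$ has an invariant metric of positive scalar curvature which agrees with the given one outside a prescribed neighbourhood of the attaching spheres.
\end{Theorem}

\section{An $\F_3$-toral \yes-$4$-manifold}\label{sec:four}

Put $\zeta=e^{2\pi i/3}$. The matrix $\operatorname{diag}(1,\zeta,\zeta^2)$ and the cyclic permutation matrix generate a subgroup $\hat H\subset \mathrm{SU}(3)$, isomorphic to the group of unitriangular $3\times3$ matrices over $\F_3$. Its quotient $H\cong(\Z/3)^2$ by the centre acts isometrically on $\C P^2$, without a common fixed point.

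Each non-central element of $\hat H$ has eigenvalues $1,\zeta,\zeta^2$. Hence each of the four subgroups of order $3$ in $H$ fixes exactly three points. These form one $H$-orbit, and a generator of the subgroup acts on their tangent spaces with eigenvalues $\zeta,\zeta^{-1}$. Thus $Q=\C P^2/H$ has four singular points. Let $Q_0$ be the complement of small open cones around them. Then $\pi_1(Q_0)=H$.

\begin{Lemma}\label{kappa}
There is a class $\kappa\in H^2(Q_0,\partial Q_0;\Z)$ with $\langle\kappa^2,[Q_0,\partial Q_0]\rangle=1$ whose image in $H^2(Q_0;\F_3)$ is $\pm u\cup v$, for any basis $u,v$ of $H^1(H;\F_3)$.
\end{Lemma}

\begin{proof}
The stabilizers act trivially on the fibres of the canonical bundle of $\C P^2$, so this bundle descends to $Q$. Let $\kappa\in H^2(Q;\Z)=H^2(Q_0,\partial Q_0;\Z)$ be its first Chern class. Its square is $9/|H|=1$.

The associated circle bundle is $S^5/\hat H\to Q$. Thus, on the total space of its restriction to $Q_0$, the $H$-covering lifts to an $\hat H$-covering. The class $u\cup v$ vanishes in $H^2(\hat H;\F_3)$, being up to sign the class of the coboundary of the upper right matrix entry. By the Gysin sequence, $u\cup v\in H^2(Q_0;\F_3)$ is a multiple of $\kappa$. It is non-zero, because $H^2(\pi_1(Q_0);\F_3)\to H^2(Q_0;\F_3)$ is injective.
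\end{proof}

Let $G=\F_3^2\otimes\F_3^2$. As $\alpha$ and $\beta$ run through the four lines in $\F_3^2$, we obtain eight planes $H_\alpha=\alpha\otimes\F_3^2$ and $H^\beta=\F_3^2\otimes\beta$ in $G$. Identify each of them with $H$ and consider the oriented $G$-manifold
\[
 \coprod_\alpha G\times_{H_\alpha}\C P^2\ \sqcup\ \coprod_\beta G\times_{H^\beta}\overline{\C P^2},
\]
where the bar reverses the orientation. Its non-free orbits come in sixteen pairs, one for each stabilizer $\alpha\otimes\beta$. The two tangent representations of a pair are isomorphic by an orientation reversing map. Equivariant $0$-surgeries along these pairs produce a closed oriented free $G$-manifold. Its quotient $Z$ consists of eight copies of $Q_0$, glued along sixteen lens spaces.

\begin{Proposition}
The $4$-manifold $Z$ is \yes\ and $\F_3$-toral.
\end{Proposition}

\begin{proof}
The first claim follows from Theorem \ref{surgery}, applied to the Fubini--Study metrics.

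Let $\kappa_j\in H^2(Z;\F_3)$ be the extension by zero of the class $\kappa$ on the $j$-th piece. Let $\omega\in H^2(Z;\F_3)$ be a product of two classes from $H^1(G;\F_3)$. By Lemma \ref{kappa}, it restricts to a multiple $\omega(j)\kappa$ on the $j$-th piece. So $\omega-\sum_j\omega(j)\kappa_j$ lies in the image of the Mayer--Vietoris coboundary of the lens spaces. This image annihilates every class which vanishes on the lens spaces. For a second such product $\omega'$, we conclude that
\[
 \langle\omega\cup\omega',[Z]\rangle=\sum_\alpha\omega(\alpha)\omega'(\alpha)-\sum_\beta\omega(\beta)\omega'(\beta).
\]

Let $c_{ik}\in H^1(G;\F_3)$ be the standard coordinates, and take $\omega=c_{11}\cup c_{12}$ and $\omega'=c_{21}\cup c_{22}$. On $H^\beta$, the classes $c_{11}$ and $c_{12}$ are linearly dependent, so $\omega(\beta)=0$. If $\alpha$ is spanned by $(s,t)$, then $(c_{11},c_{12},c_{21},c_{22})$ restricts to $(su,sv,tu,tv)$ for a basis $u,v$ of $H^1(H_\alpha;\F_3)$. Hence $\omega(\alpha)\omega'(\alpha)=s^2t^2$. Summing over $(1,0),(0,1),(1,1),(1,-1)$ gives
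\[
 \langle c_{11}\cup c_{12}\cup c_{21}\cup c_{22},[Z]\rangle=2\ne0\in\F_3.\qedhere
\]
\end{proof}

\section{Orbifolds without singularities in codimension $2$}\label{sec:orb}

All orbifolds are smooth and effective. The \emph{regular part} of an orbifold is the set of points with trivial isotropy group, and its complement is the \emph{singular set}. The next statement adapts to orbifolds the use of special equivariant handles in \cite[Section 3]{Han08}.

\begin{Proposition}\label{desing}
Let $\cW$ be a compact orbifold whose singular set has codimension at least~$3$. Suppose that $\partial\cW=M\sqcup\cX$, where $M$ lies in the regular part and $\cX$ has an orbifold metric of positive scalar curvature. Then the regular part contains a compact submanifold of codimension~$0$ with boundary $M\sqcup Z$, where $Z$ is a closed \yes-manifold.
\end{Proposition}

\begin{proof}
We use induction on the largest order of an isotropy group in $\cW$. If it is $1$, take $Z=\cX$. Otherwise, the points at which it is attained form a compact manifold $S$ with $\partial S=S\cap\cX$. Over a component of dimension $d$, a tubular neighbourhood of $S$ is a bundle with fibre $D(E)/H$. Here $E$ is an orthogonal representation of a finite group $H$ with $E^H=0$ and $\dim E\ge3$.

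Choose a handle decomposition of $S$ relative to $\partial S$. The bundle is trivial over each handle. Hence the union of a collar of $\cX$ and the tubular neighbourhood arises from the collar by successively attaching pieces
\[
 \big(D^k\times D^{d-k}\times D(E)\big)/H,\qquad 0\le k\le d.
\]
For $k=0$, the inner boundary acquires a new component, which is a quotient of a round sphere of dimension at least $2$. For $k>0$, it changes by an $H$-equivariant surgery of codimension $d-k+\dim E\ge3$ inside the chart $S^{k-1}\times\R^{d-k}\times E$. The orbifold metric lifts to an invariant metric on this chart, so Theorem \ref{surgery} applies.

The final inner boundary therefore has an orbifold metric of positive scalar curvature. Remove the collar and the tubular neighbourhood from $\cW$, and apply the induction hypothesis to what remains.
\end{proof}

We will produce such orbifolds from principal bundles over manifolds. The construction is a smooth variant of the description of abelian branched covers by line bundles and sections, compare \cite{Par}.

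Fix an odd prime $p$ and put $m=p-1$. Let $X$ and $Y$ be two copies of $\Z^m$, and set
\[
 \Pi=X\oplus Y,\qquad \hat\Pi=\Pi\oplus\Z,\qquad G=\Pi/p\Pi,\qquad \hat G=\hat\Pi/p\hat\Pi=G\oplus\F_p .
\]
We let $Y$ act on $\hat\Pi$ and $\hat G$ by the shears
\begin{equation}\label{shear}
 y\cdot(v,t)=(v+ty,t).
\end{equation}
Consider the finite $Y$-set
\[
 A=(\hat G\setminus G)\times\{0,\dots,m+2\}.
\]
The action on the second factor is trivial; this factor only serves to keep certain elements distinct. Projection to the first factor extends to an equivariant epimorphism $\lambda\colon\Z[A]\to\hat G$, where $\Z[A]$ is the free abelian group on $A$. Define
\[
 N=\ker\lambda,\qquad T=\R[A]/N,\qquad L=T\rtimes Y.
\]
Then $T$ is a torus with fundamental group $N$, and it contains $\hat G=\Z[A]/N$. The subgroup $G$ is central in the Lie group $L$.

The group $L$ acts on $\C^A$: an element $t\in\R[A]$ multiplies the coordinate $z_a$ by $e^{2\pi it_a}$, and $Y$ permutes the coordinates. In the same way, $\tilde L=(\R[A]/p\Z[A])\rtimes Y$ acts on a second copy of $\C^A$, where $t$ multiplies $w_a$ by $e^{2\pi it_a/p}$. The map $(w_a)\mapsto(w_a^p)$ is equivariant with respect to $\tilde L\to L$. Let
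\[
 K\subset K'\subset\mu:=\Z[A]/p\Z[A]
\]
be the preimages of $0$ and $G$ under $\mu\to\hat G$. They are normal in $\tilde L$, with $\tilde L/K=L$ and $K'/K=G$. Since $\lambda(a)\notin G$ for all $a\in A$,
\begin{equation}\label{noreflection}
 \text{each non-zero element of $K'$ has at least two non-zero coordinates.}
\end{equation}

\begin{Definition}
Let $P\to B$ be a smooth principal $L$-bundle over a compact manifold. A section $s$ of $P\times_L\C^A$ is \emph{generic} if, for each $k$, it is transverse to the submanifold of vectors with exactly $k$ vanishing coordinates. Near $\partial B$ we take all data to be of product form.

For a generic section and a trivializing open set $U\subset B$, put
\[
 \tilde U=\{(b,w)\in U\times\C^A\mid w_a^p=s_a(b)\text{ for all }a\in A\}.
\]
We denote by $\cO(P,s)\subset P\times_L(\C^A/K')$ the union of the quotients $\tilde U/K'$.
\end{Definition}

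By the transversality theorem, generic sections exist, and generic sections over $\partial B$ extend to generic sections over $B$.

\begin{Lemma}\label{orbifold}
If $B$ is stably complex, then $\cO(P,s)$ is a compact oriented orbifold of dimension $\dim B$, with boundary $\cO(P|_{\partial B},s|_{\partial B})$. Its singular set has codimension at least $4$. Its regular part is stably complex and carries a canonical principal $G$-bundle.
\end{Lemma}

\begin{proof}
Let $I\subset A$ index the components of $s$ which vanish at a point $b$. By genericity, the functions $s_a$, $a\in I$, are part of a coordinate system near $b$. Hence $\tilde U$ is a manifold, and above $b$ the functions $w_a$, $a\in I$, are part of a coordinate system. The transition functions of $P$ lift locally to $\tilde L$, so the $\tilde U$ with their $K'$-actions form an orbifold atlas. By \eqref{noreflection}, each non-zero element of $K'$ has a fixed set of real codimension at least $4$. The quotients $\tilde U/K$ glue to a space with $G$-action, which is a principal $G$-bundle over the regular part.

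Along the regular part, let $E$ be the pull-back of $P\times_L\C^A$, and let $E'$ be the vertical tangent bundle of $P\times_L(\C^A/K')\to B$. Both are complex bundles. The defining equations identify the normal bundle of $\cO(P,s)$ with $E$, whence $T\cO(P,s)\oplus E\cong TB\oplus E'$. This gives the stably complex structure. The resulting orientation is the one pulled back from $B$ wherever no $w_a$ vanishes.
\end{proof}

\begin{Example}[tori]\label{ex:torus}
Consider the homomorphism
\begin{equation}\label{rho}
 \rho\colon\Pi\to\hat G\rtimes Y\subset L,\qquad \rho(x,y)=\big((x,0),y\big),
\end{equation}
and the associated flat $L$-bundle $P$ over $\TT^{2m}=\sB\Pi$. The vector $(1,\dots,1)\in\C^A$ is fixed by $\hat G\rtimes Y$, so it defines a generic section $s$.

The total space of the $G$-bundle over $\cO(P,s)$ is then the covering of $\TT^{2m}$ with fibre $\mu/K=\hat G$. By \eqref{shear}, the element $(x,y)$ acts on this fibre by $(v,t)\mapsto(v+x+ty,t)$. Thus $\cO(P,s)$ is a disjoint union of $p$ tori, indexed by $t\in\F_p$, and the $G$-bundle over the $t$-th torus has monodromy $(x,y)\mapsto x+ty$. Consequently, $\cO(P,s)\to\sB G$ represents
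\begin{equation}\label{powersum}
 \sum_{t=0}^{p-1}t^m\,\tau_{2m}=-\tau_{2m}\in H_{2m}(G;\Z).
\end{equation}
\end{Example}

\begin{Definition}
A \emph{Fermat element} is an element $\nu=a_0+\dots+a_p\in N$ with pairwise distinct $a_0,\dots,a_p\in A$. It defines a homomorphism $\R/\Z\to T\subset L$, $t\mapsto t\nu$, and hence a principal bundle $P_\nu=S^{2m+1}\times_{S^1}L$ over $\C P^m$. We call the class of $\C P^m\to\sB L$ in $H_{2m}(\sB L;\Zp)$ a \emph{Fermat class}.
\end{Definition}

\begin{Lemma}\label{fermat}
For each Fermat element $\nu$, there is a generic section $s$ such that $\cO(P_\nu,s)$ has an orbifold metric of positive scalar curvature.
\end{Lemma}

\begin{proof}
The circle acts on $\C^A$ with weight $1$ in the coordinates $a_0,\dots,a_p$ and trivially in the others. Hence a section is given by the equivariant map $s\colon S^{2m+1}\to\C^A$ with
\[
 s_{a_i}(z)=z_i\quad(0\le i\le m),\qquad s_{a_p}(z)=-(z_0+\dots+z_m),\qquad s_a(z)=1\quad\text{otherwise}.
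\]
Its components vanish along hyperplanes in general position, so it is generic. Use the trivializations of $P_\nu$ given by local sections of the Hopf bundle. On each chart $\tilde U$, the formula $(b,w)\mapsto[w_{a_0}:\dots:w_{a_p}]$ defines a local diffeomorphism to the Fermat hypersurface
\[
 \Phi=\{w_0^p+\dots+w_p^p=0\}\subset\C P^p.
\]
These maps are compatible with the $K'$-actions and with changes of charts, up to the action on $\Phi$ of diagonal matrices of $p$-th roots of unity.

The class $c_1(\Phi)$ is $(p+1)-p=1$ times the hyperplane class. By Yau's theorem \cite{Yau}, it contains a unique K\"ahler form whose Ricci form is the suitably normalized restriction of the Fubini--Study form. This metric has positive Ricci curvature, and by uniqueness it is invariant under the diagonal matrices above. We pull it back to $\cO(P_\nu,s)$.
\end{proof}

\section{The torus as a sum of Fermat classes}\label{sec:alg}

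We now show that the two kinds of $L$-bundles just described are related in homology.

\begin{Proposition}\label{span}
The class $\rho_*[\TT^{2m}]\in H_{2m}(\sB L;\Zp)$ is a $\Zp$-linear combination of Fermat classes.
\end{Proposition}

In this section, the homology of spaces has coefficients in $\Zp$, and all symmetric powers $\Sym^j$ and exterior powers $\Lambda^j$ are tensored with $\Zp$. Note that $m!$ is invertible in this ring. For a free abelian group $J$, the space $K(J,2)$ has no homology in odd degrees, and the Pontryagin product gives natural isomorphisms
\[
 H_{2j}(K(J,2))\cong\Sym^jJ,\qquad 0\le j\le m.
\]
In particular, the Fermat class of $\nu$ is the image of $\nu^m/m!\in\Sym^mN=H_{2m}(\sB T)$.

It is convenient to replace $A$ at first by a set on which $Y$ acts freely. Let $A'=\Pi\times\{0,\dots,m\}$, where $Y$ acts by translation on $\Pi$. Let $F=\Z[A']$, with basis elements written $[v,i]$. The map
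\[
 \lambda'\colon F\to\hat\Pi,\qquad [v,i]\mapsto(v,1),
\]
is surjective, and equivariant by \eqref{shear}. Let $N'$ be its kernel. For $x_1,\dots,x_m\in\Pi$ and $b_0,\dots,b_m\in Y$, put $f_i(b)=[x_i+b,i]-[b,0]$ and
\begin{equation}\label{Delta}
 \Delta(x;b)=\det\begin{pmatrix}1&\cdots&1\\ f_1(b_0)&\cdots&f_1(b_m)\\ \vdots&&\vdots\\ f_m(b_0)&\cdots&f_m(b_m)\end{pmatrix}.
\end{equation}
We have $\lambda'(f_i(b))=x_i$ for all $b$. Subtracting the first column from the others therefore shows that $\Delta(x;b)\in\Sym^mN'$. A subscript $Y$ will denote coinvariants.

\begin{Lemma}\label{koszul}\quad
\begin{enumerate}
\item[(a)] $H_s(Y;\Sym^jF)=0$ for $s\ge1$ and $j\ge1$.
\item[(b)] $H_s(Y;\Sym^jN')=0$ for $s\ge1$, $0\le j\le m$ and $s+j>m$.
\item[(c)] Each element in the kernel of $(\Sym^mN')_Y\to(\Sym^mF)_Y$ is represented by a linear combination of the determinants $\Delta(x;b)$.
\end{enumerate}
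\end{Lemma}

\begin{proof}
The torsion-free group $Y$ acts freely on $A'$, hence also on the monomials of positive degree in $A'$. So $\Sym^jF$ is a free $\Zp[Y]$-module for $j\ge1$, which proves (a). It follows that $\Sym^jF\otimes\Lambda^q\hat\Pi$, with the diagonal action, is free as well.

For $1\le j\le m$, consider the equivariant Koszul complex
\begin{equation}\label{complex}
 0\to\Sym^jN'\to\Sym^jF\xrightarrow{d}\Sym^{j-1}F\otimes\Lambda^1\hat\Pi\xrightarrow{d}\cdots\xrightarrow{d}\Lambda^j\hat\Pi\to0,
\end{equation}
where $d(g_1\cdots g_k\otimes\omega)=\sum_lg_1\cdots\widehat{g_l}\cdots g_k\otimes\lambda'(g_l)\wedge\omega$. It is exact. Indeed, a non-equivariant splitting $F\cong N'\oplus\hat\Pi$ reduces this to the exactness of the polynomial de Rham complex in weights $1,\dots,j$. The latter follows by contraction with the Euler vector field, since these weights are invertible.

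All terms of \eqref{complex} except the first and the last are free. Dimension shifting gives
\begin{gather}
 H_s(Y;\Sym^jN')\cong H_{s+j}(Y;\Lambda^j\hat\Pi)\qquad(s\ge1),\label{shift1}\\
 \ker\big((\Sym^mN')_Y\to(\Sym^mF)_Y\big)\cong H_m(Y;\Lambda^m\hat\Pi).\label{shift2}
\end{gather}
As $Y=\Z^m$ has homological dimension $m$, and \eqref{shift1} holds trivially for $j=0$, we obtain (b).

By Poincar\'e duality, $H_m(Y;-)$ is naturally isomorphic to the functor of $Y$-invariants. We claim that
\begin{equation}\label{invariants}
 (\Lambda^m\hat\Pi)^Y=\Lambda^m\Pi.
\end{equation}
Write $\omega=\omega_0+e\wedge\omega_1$ with $e=(0,1)$, $\omega_0\in\Lambda^m\Pi$ and $\omega_1\in\Lambda^{m-1}\Pi$. Then $y\cdot\omega-\omega=y\wedge\omega_1$. If this vanishes for all $y$, then $\omega_1$ is divisible by the product of the $m$ basis vectors of $Y$. Hence $\omega_1=0$, which proves \eqref{invariants}.

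It remains to make \eqref{shift2} explicit on decomposable elements. Let $C_k=\Zp[Y^{k+1}]$, with differential $\partial$, be the homogeneous standard resolution, augmented by $C_{-1}=\Zp$. Fix $x_1,\dots,x_m\in\Pi$. For $0\le k\le m$, define equivariant maps $\phi_k\colon C_{k-1}\to\Sym^kF\otimes\Lambda^{m-k}\hat\Pi$ by
\[
 \phi_k(b_1,\dots,b_k)=\sum_{\sigma\in\mathfrak S_m}\sgn(\sigma)\,f_{\sigma(1)}(b_1)\cdots f_{\sigma(k)}(b_k)\otimes x_{\sigma(k+1)}\wedge\dots\wedge x_{\sigma(m)}.
\]
Since $\lambda'(f_i(b))=x_i$, we have
\[
 d\phi_k(b_1,\dots,b_k)=\sum_{l=1}^k(-1)^{k-l}\phi_{k-1}(b_1,\dots,\widehat{b_l},\dots,b_k)=(-1)^{k-1}\phi_{k-1}\partial(b_1,\dots,b_k).
\]
After adjusting signs, the $\phi_k$ thus form a map from the exact sequence
\[
 0\to\partial C_m\to C_{m-1}\to\dots\to C_0\to\Zp\to0
\]
to \eqref{complex} with $j=m$. At the right end, it sends $1$ to $m!\,x_1\wedge\dots\wedge x_m$. At the left end, it sends $\partial(b_0,\dots,b_m)$ to $\pm\Delta(x;b)$, as one sees by expanding \eqref{Delta} along the first row.

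Dimension shifting is natural. So the element of the kernel in \eqref{shift2} which corresponds to the invariant $m!\,x_1\wedge\dots\wedge x_m$ is represented in $\phi_m(\partial C_m)$, that is, by a combination of the $\Delta(x;b)$. By \eqref{invariants}, these invariants span as the $x_i$ vary. This proves (c).
\end{proof}

Next we express determinants by $m$-th powers. Let $r_0,\dots,r_m$ be rows $r_i=(r_{i,0},\dots,r_{i,m})$ of linear forms in a polynomial ring over $\Q$, and let $\mathbf 1=(1,\dots,1)$. Listing matrices by their rows, put
\[
 D(r_0,\dots,r_m)=\det(\mathbf 1;r_1-r_0;\dots;r_m-r_0)=\sum_{i=0}^m(-1)^i\det(\mathbf 1;r_0;\dots;\widehat{r_i};\dots;r_m).
\]
The second expression shows that, for any further row $r_{m+1}$,
\begin{equation}\label{cocycle}
 \sum_{j=0}^{m+1}(-1)^jD(r_0,\dots,\widehat{r_j},\dots,r_{m+1})=0.
\end{equation}

\begin{Lemma}\label{polar}
For every linear form $a$, we have
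\[
 D(r_0,\dots,r_m)=\sum_\sigma\sgn(\sigma)\,\frac{\big(a+r_{0,\sigma(0)}+\dots+r_{m,\sigma(m)}\big)^m}{m!},
\]
where $\sigma$ runs through the permutations of $\{0,\dots,m\}$.
\end{Lemma}

\begin{proof}
Expand the powers. A term which omits two of the rows cancels in the alternating sum, by transposing the values of $\sigma$ on these rows. The remaining terms involve $m$ different rows once each, and occur with coefficient $\sgn(\sigma)$. So the right-hand side is the part of degree $m$ of
\[
 \sum_\sigma\sgn(\sigma)\prod_{i=0}^m\big(1+r_{i,\sigma(i)}\big)=\det(\mathbf 1+r_0;\dots;\mathbf 1+r_m)=\det(\mathbf 1+r_0;r_1-r_0;\dots;r_m-r_0).
\]
This part is $D(r_0,\dots,r_m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{span}]
Give $\R[A']$ the direct limit topology and form the groups
\[
 L'=(\R[A']/N')\rtimes Y,\qquad L''=(\R[A']/F)\rtimes Y.
\]
Their classifying spaces fibre over $\sB Y$ with fibres $K(N',2)$ and $K(F,2)$. The equivariant map $A'\to A$, $[v,i]\mapsto((v\bmod p,1),i)$, sends $N'$ to $N$ and induces $L'\to L$. Formula \eqref{rho} defines a lift $\rho'\colon\Pi\to\hat\Pi\rtimes Y\subset L'$ of $\rho$. Put $\theta=\rho'_*[\TT^{2m}]\in H_{2m}(\sB L')$.

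\emph{Step 1: $\theta$ comes from the fibre.} In total degree $2m$, the Serre spectral sequence for $\sB L'$ has the terms $H_s(Y;\Sym^jN')$ with $s+2j=2m$. If $s\ge1$, then $j<m$ and $s+j=2m-j>m$, so the term vanishes by Lemma \ref{koszul}(b). Hence $\theta$ is the image of some $z\in(\Sym^mN')_Y$.

\emph{Step 2: $z$ is a combination of determinants.} The composition $\Pi\to L'\to L''$ factors through $Y=\Z^m$. Therefore $\theta$ maps to zero in $H_{2m}(\sB L'')$. On the other hand, the edge map $(\Sym^mF)_Y\to H_{2m}(\sB L'')$ is injective. Indeed, differentials into this corner start from subquotients of $H_s(Y;\Sym^jF)$ with $s\ge2$ and $s+2j=2m+1$. These groups vanish by Lemma \ref{koszul}(a) if $j\ge1$, and because $2m+1>m$ if $j=0$. So $z$ maps to zero in $(\Sym^mF)_Y$, and Lemma \ref{koszul}(c) applies.

\emph{Step 3: determinants are combinations of Fermat classes.} Given $\Delta(x;b)$, set $x_0=0$ and define $m+2$ rows with entries in $A$ by
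\[
 r_{i,k}=\big((x_i+b_k,1),i\big)\quad(0\le i\le m),\qquad r_{m+1,k}=\big((b_k,2),m+1\big),
\]
where the first entries are read mod $p$. The last row lies in $A$ because $p$ is odd. The image of $\Delta(x;b)$ in $\Sym^mN$, viewed inside the rational polynomial ring on $A$, is $D(r_0,\dots,r_m)$. By \eqref{cocycle}, it suffices to treat $D(r_0,\dots,\widehat{r_j},\dots,r_{m+1})$ for $0\le j\le m$.

Let $I=\{0,\dots,m+1\}\setminus\{j\}$. For a bijection $\sigma\colon I\to\{0,\dots,m\}$, the element
\[
 g=\sum_{i\in I}\lambda\big(r_{i,\sigma(i)}\big)=\Big(\sum_{i\le m,\ i\ne j}x_i+\sum_{k=0}^mb_k,\ m+2\Big)\in\hat G
\]
does not depend on $\sigma$. Moreover $g\notin G$, since $m+2\equiv1\bmod p$. Hence $a=(-g,m+2)$ belongs to $A$, and
\[
 \nu_\sigma=a+\sum_{i\in I}r_{i,\sigma(i)}
\]
belongs to $N$. Its $m+2=p+1$ summands have distinct second entries, so $\nu_\sigma$ is a Fermat element. By Lemma \ref{polar}, the determinant in question is a signed sum of the elements $\nu_\sigma^m/m!$.
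\end{proof}

\section{Toral \yes-manifolds in higher dimensions}\label{sec:main}

To pass from homology to bordism, we use standard facts on complex bordism, see \cite{Stong}.

\begin{Lemma}\label{thom}
For any CW complex $C$, the kernel of $\Omega^U_{2m}(C)\otimes\Zp\to H_{2m}(C;\Zp)$ is spanned by classes of the form $[\C P^d\times B\to B\to C]$ with $d\ge1$.
\end{Lemma}

\begin{proof}
The ring $\Omega^U_*\otimes\Zp$ is polynomial, and $\C P^1,\dots,\C P^{p-1}$ can be taken as its generators of degree at most $2p-2$. The $p$-local Atiyah--Hirzebruch spectral sequence has $E^2_{s,t}=H_s(C;\Zp)\otimes\Omega^U_t$, and its first possibly non-zero differential is $d^{2p-1}$. Thus all classes in $H_s(C;\Zp)$ with $s\le2p-2$ lift to $p$-local bordism. Each filtration quotient $E^\infty_{s,t}$ with $s+t=2m$ and $t>0$ is therefore spanned by products as in the statement. The claim follows by induction over the filtration.
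\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{span} and Lemma \ref{thom}, there are an integer $k>0$ prime to $p$ and a compact stably complex manifold $W$ with a principal $L$-bundle $P$, which is a bordism from $k$ copies of the flat bundle in Example \ref{ex:torus} to a disjoint union of bundles of two types:
\begin{itemize}
\item[$\triangleright$] bundles $P_\nu$ over $\pm\C P^m$, where $\nu$ is a Fermat element;
\item[$\triangleright$] bundles over $\C P^d\times B$, $d\ge1$, pulled back from closed manifolds $B$.
\end{itemize}
Over the tori we use the section of Example \ref{ex:torus}, and over $\pm\C P^m$ that of Lemma \ref{fermat}. Over $\C P^d\times B$ we pull back a generic section from $B$. The orbifold associated with the latter is the product of $\C P^d$ and a closed orbifold, and it has positive scalar curvature once $\C P^d$ is scaled small.

Extend these sections to a generic section $s$ over $W$. By Lemma \ref{orbifold}, Proposition \ref{desing} applies to $\cW=\cO(P,s)$, where $M$ is the union of the $kp$ tori. We obtain a closed \yes-manifold $Z$ of dimension $2m=2p-2$ which is bordant to $M$ inside the regular part of $\cW$. Since this part is stably complex and carries a $G$-bundle, $Z$ is stably complex and comes with a map to $\sB G$. By \eqref{powersum}, this map represents $-k\tau_{2m}$. After replacing $Z$ by a suitable number of copies, it represents $\tau_{2m}$. Then $Z\times\TT^{\ell-2m}$ is \yes\ and represents $\tau_\ell$ for all $\ell\ge2m$.

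For (b), choose a complex line bundle $\xi$ over $Z$ with $c_1(\xi)\equiv w_2(Z)\bmod2$, and let $q\colon Z'\to Z$ be the circle bundle of $\xi^{\otimes p}$. It is \yes, by a connection metric with short fibres. It is spin, since $p$ is odd and hence $w_2(Z')=q^*w_2(Z)$ is the reduction of $q^*c_1(\xi^{\otimes p})=0$. The circle bundle of $\xi$ is a cyclic $p$-fold covering of $Z'$. It defines a class $c_0\in H^1(Z';\F_p)$ which is $1$ on the fibres of $q$. For the coordinate classes $c_1,\dots,c_{2m}\in H^1(G;\F_p)$, integration along the fibre gives
\[
 \langle c_0\cup q^*(c_1\cup\dots\cup c_{2m}),[Z']\rangle=\pm\langle c_1\cup\dots\cup c_{2m},[Z]\rangle\ne0.
\]
So for $\ell\ge2p-1$, the spin \yes-manifold $Z'\times\TT^{\ell-2m-1}$ represents an $\F_p$-toral class of $(\Z/p)^\ell$.

In both cases, we make the manifold connected by connected sums. Its fundamental group then maps onto $(\Z/p)^\ell$, because the coordinate classes have non-zero product and are therefore linearly independent. We kill the kernel by surgeries along finitely many circles, framed compatibly with the spin structure in case (b). These surgeries have codimension $\ell-1\ge3$. They preserve both the \yes-property and the homology class.
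\end{proof}

Taking products with tori, we obtain the counterexamples to \cite[Conjecture 4.6]{GH}.

\begin{Corollary}\label{counter}
Let $\F$ be a field of odd characteristic $p$ and let $2p-2\le\ell\le n$. Then there is a closed oriented tor-$\ell/\F$-enlargeable \yes-manifold of dimension $n$ with fundamental group $(\Z/p)^\ell\times\Z^{n-\ell}$. If $\ell\ge2p-1$, it can be chosen to be spin.
\end{Corollary}

Table \ref{tab} combines this with the results of \cite[Section 4]{GH}.

\begin{table}[ht]\renewcommand{\arraystretch}{1.2}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$\charac\F$ & none exist ($n\le7$) & examples exist & open\\ \hline
$0$ & all $\ell$ & -- & --\\ \hline
$2$ & $\ell\le2$ & $\ell\ge3$ & --\\ \hline
$3$ & $\ell\le3$ & $\ell\ge4$ (new) & --\\ \hline
$p\ge5$ & $\ell\le3$ & $\ell\ge2p-2$ (new) & $4\le\ell\le2p-3$\\ \hline
\end{tabular}
\medskip
\caption{Closed oriented tor-$\ell/\F$-enlargeable \yes-manifolds of dimension $n$.}\label{tab}
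\end{table}

\begin{Remark}
Two further conjectures in \cite[Section 6]{GH} fail as well. Let $Z$ be as in Theorem \ref{main}. The foliation of $Z\times S^1$ by copies of $Z$ has leaves of positive scalar curvature, contrary to the conjecture on tor-non-enlargeability of foliations. For the short/long neck torality inequality, consider $Z\times[-R,R]$ with a map to $S^1$ which wraps $[-1,1]$ once around the circle and is constant elsewhere. This map is area decreasing and has toral fibres. The necks become arbitrarily long as $R\to\infty$, while the scalar curvature is unchanged.
\end{Remark}

\section{Elementary abelian fundamental groups and \yes-powers}

Rosenberg \cite{Ros} conjectured that a closed manifold with fundamental group of odd order is \yes\ whenever its universal cover is. In dimensions at least $5$, this is the form that the Gromov--Lawson--Rosenberg conjecture takes for such groups: the only obstruction should be Hitchin's invariant $\alpha(V)\in KO_n$ of spin manifolds \cite{Hit}.

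\begin{Theorem}\label{glr}
Let $p$ be an odd prime, and let $V$ be a closed connected manifold of dimension $n\ge5$ with fundamental group $(\Z/p)^r$, where $r$ is arbitrary.
\begin{enumerate}
\item[(a)] If $V$ is not spin and $n\ge2p-2$, then $V$ is \yes.
\item[(b)] If $V$ is spin and $n\ge2p-1$, then $V$ is \yes\ if and only if $\alpha(V)=0$.
\end{enumerate}
For $p=3$, both statements hold for all $n\ge5$.
\end{Theorem}

\begin{proof}
For $\F_p$-atoral $V$, the conclusions of (a) and (b) hold in all dimensions $n\ge5$ by the work of Botvinnik--Rosenberg \cite{BR1,BR2}, as completed by Hanke \cite{Han16}. We reduce to this case. The condition $\alpha(V)=0$ in (b) is necessary by \cite{Hit}, so we assume it.

Put $\Gamma=(\Z/p)^r$. We work in the oriented bordism of $\sB\Gamma$ in case (a), and in spin bordism in case (b). Let $Z$ be the corresponding $n$-manifold from Theorem \ref{main}. For an $n$-element subset $I\subset\{1,\dots,r\}$, let $c_I\in H^n(\Gamma;\F_p)$ be the product of the coordinate classes indexed by $I$. Let $Z_I\to\sB\Gamma$ be $Z$, mapped via the coordinate inclusion $(\Z/p)^I\subset\Gamma$. Then $\langle c_J,[Z_I]\rangle\ne0$ exactly when $J=I$. So there are integers $t_I\ge0$ such that all $c_J$ vanish on the bordism class
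\[
 [V\to\sB\Gamma]-\sum_It_I[Z_I\to\sB\Gamma].
\]

By connected sums and surgeries along circles, this class is represented by the classifying map of a connected manifold $V'$ with fundamental group $\Gamma$. By construction, $V'$ is $\F_p$-atoral. In case (a), it is not spin: as $\Gamma$ has odd order, $w_2(V)$ is non-zero on some $2$-sphere, and the surgeries can be kept away from this sphere. In case (b), we have $\alpha(V')=\alpha(V)=0$, since $Z$ is \yes.

Thus $V'$ is \yes, and $[V\to\sB\Gamma]$ is represented by a \yes-manifold. The bordism theorem \cite[Theorem 1.5]{RS} now shows that $V$ is \yes.
\end{proof}

The \yes-products of \no-manifolds in \cite[Theorem 5.1 and Example 5.2]{GH} rely on torsion of coprime orders in the two factors. A single prime now suffices, and the factors may be equal.

\begin{Example}\label{powers}
Kill the $p$-multiples of three standard generators of $\pi_1(\TT^4)$ by surgery, take the connected sum with $\C P^2$, and multiply by $\TT^{n-4}$, where $4\le n\le7$. The resulting manifold $V$ has non-spin universal cover and fundamental group $(\Z/p)^3\times\Z^{n-3}$, and it represents $\tau_3\times[\TT^{n-3}]$. It is tor-$3/\F_p$-enlargeable, hence \no, by \cite[Example 2.13 and Theorem 4.3]{GH}.

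If $3k\ge2p-2$, then the class $\pm\tau_{3k}\times[\TT^{k(n-3)}]$ of the Cartesian power $V^k$ is represented by a \yes-manifold, by Theorem \ref{main}. For closed connected oriented manifolds of dimension at least $5$ with non-spin universal cover, this suffices for the \yes-property \cite[Theorem A.1]{GH}. So $V^k$ is \yes. For $p=3$, this applies to $V\times V$.
\end{Example}

\section{A conjecture}\label{sec:conj}

Our construction stops at dimension $2p-2$ for two separate reasons. The power sum in \eqref{powersum} vanishes mod $p$ for $0<m<p-1$. Also, the Fermat hypersurface of degree $p$ and complex dimension $m$ has positive first Chern class only for $m\ge p-1$. The agreement of these two thresholds suggests the following corrected form of the conjecture of Gromov and Hanke.

\begin{Conjecture}
Let $\F$ be a field of odd characteristic $p$ and let $\ell\le2p-3$. Then every closed oriented tor-$\ell/\F$-enlargeable manifold is \no.
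\end{Conjecture}

For $p=3$ and manifolds of dimension at most $7$, this is \cite[Theorem 4.3]{GH}. For $p\ge5$, we have no proof even for $\F_p$-toral $4$-manifolds. By Corollary \ref{counter}, the bound $2p-3$ cannot be raised for any $p$.

\begin{thebibliography}{99}

\bibitem{BB} L. B\'erard Bergery, Scalar curvature and isometry group, in \emph{Spectra of Riemannian Manifolds}, Kaigai, Tokyo, 1983, 9--28.

\bibitem{BZ} Y. Bi, J. Zhu, Positive scalar curvature obstructions via singular dimension descent, arXiv:2606.20528.

\bibitem{BR1} B. Botvinnik, J. Rosenberg, The Yamabe invariant for non-simply connected manifolds, \emph{J. Differential Geom.} \textbf{62} (2002), 175--208.

\bibitem{BR2} B. Botvinnik, J. Rosenberg, Positive scalar curvature for manifolds with elementary abelian fundamental group, \emph{Proc. Amer. Math. Soc.} \textbf{133} (2005), 545--556.

\bibitem{GH} M. Gromov, B. Hanke, Torsion obstructions to positive scalar curvature, \emph{SIGMA} \textbf{20} (2024), 069, arXiv:2112.04825.

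\bibitem{GL} M. Gromov, H.B. Lawson, The classification of simply connected manifolds of positive scalar curvature, \emph{Ann. of Math.} \textbf{111} (1980), 423--434.

\bibitem{Han08} B. Hanke, Positive scalar curvature with symmetry, \emph{J. Reine Angew. Math.} \textbf{614} (2008), 73--115, arXiv:math/0512284.

\bibitem{Han16} B. Hanke, Bordism of elementary abelian groups via inessential Brown--Peterson homology, \emph{J. Topol.} \textbf{9} (2016), 725--746, arXiv:1503.04563.

\bibitem{Han21} B. Hanke, Positive scalar curvature on manifolds with odd order abelian fundamental groups, \emph{Geom. Topol.} \textbf{25} (2021), 497--546, arXiv:1908.00944.

\bibitem{Hit} N. Hitchin, Harmonic spinors, \emph{Adv. Math.} \textbf{14} (1974), 1--55.

\bibitem{Jia1} R. Jia, The Schoen--Yau--Schick obstruction in all dimensions, arXiv:2611.24429.

\bibitem{Jia2} R. Jia, The sharp SYS cube inequality in all dimensions, arXiv:2612.20934.

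\bibitem{Jo} M. Joachim, Toral classes and the Gromov--Lawson--Rosenberg conjecture for elementary abelian $2$-groups, \emph{Arch. Math.} \textbf{83} (2004), 461--466.

\bibitem{MT} A. Mantione, R. Torres, Geography of $4$-manifolds with positive scalar curvature, arXiv:2105.12162.

\bibitem{OAI} OpenAI, Positive scalar curvature forces rational inessentiality, preprint, 2026, github.com/openai/math.

\bibitem{Par} R. Pardini, Abelian covers of algebraic varieties, \emph{J. Reine Angew. Math.} \textbf{417} (1991), 191--213.

\bibitem{Ros} J. Rosenberg, $C^*$-algebras, positive scalar curvature, and the Novikov conjecture III, \emph{Topology} \textbf{25} (1986), 319--336.

\bibitem{RS} J. Rosenberg, S. Stolz, A ``stable'' version of the Gromov--Lawson conjecture, \emph{Contemp. Math.} \textbf{181} (1995), 405--418, arXiv:dg-ga/9407002.

\bibitem{Sch} T. Schick, A counterexample to the (unstable) Gromov--Lawson--Rosenberg conjecture, \emph{Topology} \textbf{37} (1998), 1165--1168.

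\bibitem{SY} R. Schoen, S.-T. Yau, On the structure of manifolds with positive scalar curvature, \emph{Manuscripta Math.} \textbf{28} (1979), 159--183.

\bibitem{Stong} R.E. Stong, \emph{Notes on Cobordism Theory}, Princeton University Press, 1968.

\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation~I, \emph{Comm. Pure Appl. Math.} \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
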